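# The large sieve for square moduli beyond the Baier–Zhao bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the large sieve inequality for the moduli $q^2$, $q\le Q$, holds with constant $O(N^\varepsilon(Q^3+N+QN^{4/5}))$. At the critical length $N=Q^3$ this lowers the loss against Zhao's conjecture from $Q^{1/2}$ to $Q^{2/5}$. The exponent $1/2$ dates from 2004 and had been improved only under unproved hypotheses. We also treat $k$-th power moduli and deduce a sixth moment bound for Dirichlet $L$-functions of square conductor.

## 1. Introduction

Write $e(x)=e^{2\pi ix}$, and let $\|x\|$ be the distance from $x$ to the nearest integer. Implied constants depend only on $k$ and on $\varepsilon>0$, which may change from line to line.

For integers $k\ge2$ and $Q,N\ge1$, let $\Delta_k(Q,N)$ be the least constant such that

$$
\sum_{q\le Q}\ \sum_{\substack{1\le a\le q^k\\(a,q)=1}}\Bigl|\sum_{M<n\le M+N}c_n\,e\Bigl(\frac{an}{q^k}\Bigr)\Bigr|^2\le \Delta_k(Q,N)\sum_{M<n\le M+N}|c_n|^2
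$$

for all integers $M$ and all complex numbers $c_n$. Zhao [18] conjectured that

$$
\Delta_k(Q,N)\ll (QN)^\varepsilon(Q^{k+1}+N).\tag{1}
$$

The two terms balance at the *critical point* $N=Q^{k+1}$. The problem is to bound the size of a cluster of fractions,

$$
P_k(\alpha)=\#\Bigl\{(a,q)\in\mathbb Z^2:\ 1\le q\le Q,\ (a,q)=1,\ \Bigl|\frac a{q^k}-\alpha\Bigr|\le\frac1N\Bigr\}.
$$

### Previous results

The best unconditional bound for squares is due to Baier and Zhao [8]:

$$
\Delta_2(Q,N)\ll (QN)^\varepsilon\Bigl(Q^3+N+\min\{NQ^{1/2},\,Q^2N^{1/2}\}\Bigr).\tag{2}
$$

At $N=Q^3$ this gives $\Delta_2\ll NQ^{1/2+\varepsilon}$, which Zhao [18] had already proved in 2004. Replacing $1/2$ by any smaller exponent has been an open problem since then. It is the central problem of Baier's paper [3].

Baier obtained a smaller exponent under hypotheses on additive energies of modular square roots [2]. In [4] he obtained the exponent $1/3$ under Hooley's Hypothesis $R^*$ for short Salié sums.

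For general $k$, put

$$
\sigma=\sigma_k=\frac1{\min\{2^{k-1},\,k(k-1)\}},\qquad\text{so that }\sigma_2=\tfrac12 .
$$

The best bound we know of at the critical point is $\Delta_k\ll NQ^{1-\sigma+\varepsilon}$, due to Zhao [18] for $k\le5$ and to Halupczok [13] for $k\ge6$. Other ranges are treated in [6, 7, 9, 15]. Conjecture (1) follows from the classical large sieve when $N\le Q^k$. For cubes, [7] extends this to $N\le Q^{28/9}$.

### New results

**Theorem 1.** *Uniformly for real $\alpha$ and integers $Q,N\ge1$,*

$$
P_2(\alpha)\ll N^\varepsilon\Bigl(1+\frac{Q^3}N+\frac{Q}{N^{1/5}}\Bigr),
\qquad
\Delta_2(Q,N)\ll N^\varepsilon\bigl(Q^3+N+QN^{4/5}\bigr).
$$

*In particular, $\Delta_2(Q,N)\ll NQ^{2/5+\varepsilon}$ when $N=Q^3$.*

This settles the problem of [3] unconditionally. It improves (2) by a power of $Q$ for $N=Q^\theta$ whenever $5/2<\theta<10/3$. It does not prove the full conjecture (1), and for $10/3\le\theta<4$ it does not improve (2).

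**Theorem 2.** *For every $k\ge3$,*

$$
\Delta_k(Q,N)\ll N^\varepsilon\bigl(Q^{k+1}+N+QN^{k/(k+\sigma)}\bigr).
$$

*Hence (1) holds for $N\le Q^{k+\sigma}$. At the critical point,*

$$
\Delta_k(Q,N)\ll NQ^{1-\sigma(k+1)/(k+\sigma)+\varepsilon}.
$$

For cubes, the critical exponent drops from $3/4$ to $9/13$, and (1) holds for $N\le Q^{13/4}$.

The critical point for squares is the length that occurs in the following sixth moment. A star restricts a sum to primitive characters.

**Corollary 3.** *We have*

$$
\sum_{q\le Q}\ \sum_{\chi\bmod q^2}^{*}|L(\tfrac12,\chi)|^6\ll Q^{17/5+\varepsilon}.
$$

Here (2) gives the exponent $7/2$, and the Lindelöf hypothesis predicts $3$.

### The method

A related estimate is the one with which Durkan and Pearce-Crump [12] handle conductors divisible by a large prime square, in their work on the non-vanishing of $L(1/2,\chi)$. In the proof of their Lemma 9.3 they count the points of a modular parabola in a short arc. For an odd prime $p$, a unit $c$, a parameter $1\le B<p$ and an arc $I$ of length $O(pB)$, their bound is

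$$
\#\{|y|\le pB:\ cy^2\bmod p^2\in I\}\ll p^\varepsilon(B^2+p^{1/2}B^{3/2}).\tag{3}
$$

They separate the mean value and apply Cauchy's inequality to the rest. They then bound the resulting second moment by factoring $y^2-y'^2$ and using the divisor bound.

A cluster of fractions with square denominators leads to the same count. With $B=1$, $Q=p$ and $N=p^3$, (3) gives $P_2(c/p^2)\ll Q^{1/2+\varepsilon}$, which is exactly the barrier in (2). Our argument differs in two ways.

First, we count points on a longer parabola. A reduced fraction $a/q^2$ has the $K$ unreduced forms $at^2/(qt)^2$ with $t\le K$. So a cluster of $P$ fractions gives $KP$ integers $y\le KQ$ with $\|\alpha y^2\|\le K^2Q^2/N$.

Second, we keep the second moment centred, whereas [12] majorises it by the uncentred one. Weyl's differencing argument then bounds the deviation from the mean by about $(KQ)^{1/2}$. Thus the contribution of the cluster grows like $K$, while the error grows only like $K^{1/2}$. At $N=Q^3$ we obtain

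$$
KP\ll Q^\varepsilon\bigl(K^3+(KQ)^{1/2}\bigr),
$$

and $K=Q^{1/5}$ gives $P\ll Q^{2/5+\varepsilon}$.

This requires $\alpha$ to be far from rationals of small denominator. The other $\alpha$ are handled by an elementary count of the kind used in [1, 4, 7]. As in [4], we allow denominators larger than $\sqrt N$ in Dirichlet's theorem.

The Weyl-type estimate is classical in substance, and Zhao [18] used such an estimate with $K=1$. The gain comes from the dilation. The underlying symmetry $(y,m)\mapsto(ty,t^2m)$ of the congruence $by^2\equiv m$ is also familiar from the problem of finding small values of $\|\alpha y^2\|$; compare Zaharescu [17]. The dilation uses the homogeneity of $q^k$. For general polynomial moduli the analogue of (1) is false [5].

The proof of Theorem 1 is self-contained apart from Dirichlet's approximation theorem and the divisor bound.

## 2. Reduction to counting, and dilation

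The first lemma is standard, and the proof is Gallagher's.

**Lemma 4.** $\Delta_k(Q,N)\ll N\sup_\alpha P_k(\alpha)$.

*Proof.* Put $T(x)=\sum_{n=1}^Nc_{M+n}e(nx)$. For every real $x$,

$$
|T(x)|^2\le\int_{x-1/N}^{x+1/N}G(\alpha)\,d\alpha,\qquad G=\frac N2|T|^2+2|TT'|.
$$

Sum this over the fractions $x=a/q^k$ in the definition of $\Delta_k$. Since $G$ has period $1$, the right-hand sides add up to $\int_0^1P_k(\alpha)G(\alpha)\,d\alpha$. Parseval's identity and Cauchy's inequality give $\int_0^1G\le(\frac12+4\pi)N\sum|c_n|^2$. ∎

**Lemma 5 (dilation).** *Let $L\ge Q$ be an integer with $L^k<N/2$. Then*

$$
P_k(\alpha)\le\frac{2Q}{L}\,\#\Bigl\{1\le y\le L:\ \|\alpha y^k\|\le\frac{L^k}N\Bigr\}.
$$

*Proof.* Let $K=\lfloor L/Q\rfloor$, so that $K\ge L/(2Q)$. For a pair $(a,q)$ counted by $P_k(\alpha)$ and an integer $1\le t\le K$, put $y=tq$. Then $y\le L$ and

$$
|\alpha y^k-at^k|=y^k\Bigl|\alpha-\frac a{q^k}\Bigr|\le\frac{L^k}N<\frac12 .
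$$

So $y$ belongs to the set in the statement.

The map $(a,q,t)\mapsto y$ is injective. Indeed, $y$ determines $at^k$, which is the integer nearest to $\alpha y^k$. It therefore determines the rational number $at^k/y^k=a/q^k$. Since $(a,q)=1$, this determines $a$ and $q$, and then $t=y/q$. The set thus has at least $KP_k(\alpha)$ elements. ∎

## 3. Clusters near a rational of small denominator

**Lemma 6.** *Let $L\ge Q$. Suppose that $(b,r)=1$, $1\le r\le L$ and $|r\alpha-b|\le L/N$. Then*

$$
P_k(\alpha)\ll1+r^\varepsilon\,\frac{LQ^k}N .
$$

*Proof.* Put $z=\alpha-b/r$ and $w=\max(1,N|z|)$. The hypotheses give $rw\le L$. To a pair $(a,q)$ counted by $P_k(\alpha)$ attach the integer $m=ar-bq^k$. Then

$$
bq^k\equiv-m\pmod r,\qquad \Bigl|\frac m{rq^k}-z\Bigr|\le\frac1N,\qquad |m|\le M_0:=\frac{2rwQ^k}N.\tag{4}
$$

The pair $(m,q)$ determines $a$. If $m=0$, then $a/q^k=b/r$, and this accounts for at most one pair.

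Fix $m\ne0$. We claim that the corresponding values of $q$ lie in an interval of length $4Q/w$. This is trivial if $w\le2$. If $w>2$, then $w=N|z|$, and by (4) any two such values $q_1<q_2$ satisfy

$$
\frac{q_2}{q_1}\le\Bigl(\frac{q_2}{q_1}\Bigr)^k\le\frac{|z|+1/N}{|z|-1/N}=\frac{w+1}{w-1}\le1+\frac4w .
$$

This proves the claim. Let $\rho(m)$ be the number of solutions $x\bmod r$ of $bx^k\equiv-m\pmod r$. We obtain

$$
P_k(\alpha)\le1+\Bigl(1+\frac{4Q}{rw}\Bigr)\sum_{0<|m|\le M_0}\rho(m).\tag{5}
$$

Next we show that

$$
\rho(m)\le(2k)^{\omega(r)}(m,r),\tag{6}
$$

where $\omega(r)$ is the number of primes dividing $r$. By the Chinese remainder theorem it suffices to treat $r=p^j$. Write $(m,p^j)=p^f$. If $f=j$, the bound is trivial.

If $f<j$, a solution exists only when $k\mid f$. It then has the form $x=p^{f/k}u$, with $u$ a unit modulo $p^{j-f/k}$, and the congruence prescribes $u^k$ modulo $p^{j-f}$. The unit group modulo $p^{j-f}$ is cyclic, or is the product of a cyclic group and a group of order $2$. So there are at most $2k$ possibilities for $u\bmod p^{j-f}$. Each has $p^{f-f/k}\le p^f$ lifts modulo $p^{j-f/k}$. This proves (6).

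For every $M_0>0$,

$$
\sum_{1\le m\le M_0}(m,r)\le\sum_{d\mid r}d\,\lfloor M_0/d\rfloor\le M_0\,\tau(r).
$$

Since $(2k)^{\omega(r)}\tau(r)\ll r^\varepsilon$, the sum in (5) is $O(r^\varepsilon M_0)$. Hence

$$
P_k(\alpha)\ll1+r^\varepsilon(rw+Q)\frac{Q^k}N\ll1+r^\varepsilon\frac{LQ^k}N .\qquad∎
$$

## 4. Points of a parabola in a short arc

We need two standard spacing estimates.

**Lemma 7.** *Suppose that $r\ge1$, $(b,r)=1$ and $|\alpha-b/r|\le r^{-2}$. For $X,L\ge1$ and $\delta>0$,*

$$
\sum_{1\le n\le X}\min\bigl(L,\|\alpha n\|^{-1}\bigr)\ll\Bigl(\frac Xr+1\Bigr)(L+r\log2r),\tag{7}
$$

$$
\#\{1\le n\le X:\ \|\alpha n\|\le\delta\}\ll X\delta+\frac Xr+r\delta.\tag{8}
$$

*Proof.* For an integer $d$ with $0<|d|\le r/2$,

$$
\|\alpha d\|\ge\frac1r-\frac{|d|}{r^2}\ge\frac1{2r}.\tag{9}
$$

Cover $[1,X]$ by $O(X/r+1)$ intervals of length $r/2$. As $n$ runs over one of them, the points $\alpha n$ are $1/(2r)$-separated modulo $1$. This gives (7). It also bounds the count in (8) by $O((X/r+1)(r\delta+1))$.

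That bound implies (8) if $X/r+r\delta\ge1/2$. Otherwise $X<r/2$ and $\delta<1/(2r)$, so the count is zero by (9). ∎

**Proposition 8.** *Let $k\ge2$, and let $H,L\ge1$ be integers. Suppose that*

$$
(b,r)=1,\qquad\Bigl|\alpha-\frac br\Bigr|\le\frac1{r^2},\qquad L\le r\le4HL^{k-1}.\tag{10}
$$

*Then, uniformly for real $\beta$,*

$$
\#\Bigl\{1\le y\le L:\ \|\alpha y^k-\beta\|\le\frac1{2H}\Bigr\}\ll\frac LH+(HL)^\varepsilon L^{1-\sigma}.
$$

We prove the case $k=2$ here and the case $k\ge3$ in Section 6. Both use the Fejér kernel

$$
F(x)=\Bigl|\frac1H\sum_{h=1}^He(hx)\Bigr|^2=\sum_{|h|<H}f_h\,e(hx),\qquad f_h=\frac1H\Bigl(1-\frac{|h|}H\Bigr).
$$

It is nonnegative, and $F(x)\ge4/\pi^2$ when $\|x\|\le1/(2H)$. Put $S(\theta)=\sum_{y=1}^Le(\theta y^k)$. The count in the proposition is at most $\pi^2W(\beta)/4$, where

$$
W(\beta)=\sum_{y=1}^LF(\alpha y^k-\beta)=\frac LH+\sum_{0<|h|<H}f_h\,S(h\alpha)\,e(-h\beta).\tag{11}
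$$

*Proof of Proposition 8 for $k=2$.* The function $W$ has mean $L/H$ and variance

$$
\mathcal V=\int_0^1\Bigl|W(\beta)-\frac LH\Bigr|^2d\beta=\sum_{0<|h|<H}f_h^2\,|S(h\alpha)|^2\le\frac2{H^2}\sum_{h=1}^H|S(h\alpha)|^2 .
$$

Cauchy's inequality in (11) gives

$$
W(\beta)\le\frac LH+(2H\mathcal V)^{1/2}.\tag{12}
$$

To estimate $\mathcal V$, expand $|S(h\alpha)|^2$ and factor $y^2-y'^2=d(2y'+d)$, where $d=y-y'$. For each $d\ne0$ the sum over $y'$ is a geometric progression. Hence

$$
|S(h\alpha)|^2\le L+2\sum_{1\le d<L}\min\bigl(L,\|2hd\alpha\|^{-1}\bigr).
$$

Each positive integer $n\le2HL$ has $O((HL)^\varepsilon)$ representations as $2hd$. By (7),

$$
\sum_{h=1}^H|S(h\alpha)|^2\ll HL+(HL)^\varepsilon\Bigl(\frac{HL}r+1\Bigr)(L+r\log2r).
$$

Since $L\le r\le4HL$, the right side is $O((HL)^{1+\varepsilon})$. Thus $\mathcal V\ll(HL)^\varepsilon L/H$, and (12) gives

$$
W(\beta)\ll \frac LH+(HL)^\varepsilon L^{1/2}.\qquad∎
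$$

## 5. Proof of Theorems 1 and 2

We deduce both theorems from Proposition 8. Set

$$
L=\max\bigl(Q,\lceil N^{1/(k+\sigma)}\rceil\bigr).
$$

We shall prove that, for every real $\alpha$,

$$
P_k(\alpha)\ll1+N^\varepsilon\,\frac{QL^k}N.\tag{13}
$$

If $L^k\ge N/2$, then (13) follows from the trivial bound

$$
P_k(\alpha)\le\sum_{q\le Q}\Bigl(1+\frac{2q^k}N\Bigr)\le\frac{4QL^k}N .
$$

So assume that $L^k<N/2$. By Dirichlet's theorem there are coprime integers $b,r$ with

$$
1\le r\le\frac NL,\qquad|r\alpha-b|\le\frac LN .
$$

*Case 1: $r\le L$.* Lemma 6 gives $P_k(\alpha)\ll1+N^\varepsilon LQ^k/N$. Since $Q\le L$, we have $LQ^k\le QL^k$, and (13) follows.

*Case 2: $r>L$.* Put $H=\lfloor N/(2L^k)\rfloor\ge1$. Then

$$
\frac N{4L^k}\le H\le\frac N{2L^k}.
$$

It follows that $r\le N/L\le4HL^{k-1}$. Also $|\alpha-b/r|\le L/(rN)\le r^{-2}$, so (10) holds. Moreover $L^k/N\le1/(2H)$ and $HL\le N$. Lemma 5 and Proposition 8 with $\beta=0$ now give

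$$
P_k(\alpha)\ll\frac QL\Bigl(\frac LH+N^\varepsilon L^{1-\sigma}\Bigr)\ll\frac{QL^k}N+N^\varepsilon QL^{-\sigma}.
$$

Since $L^{k+\sigma}\ge N$, we have $L^{-\sigma}\le L^k/N$. This proves (13).

Finally $QL^k\ll Q^{k+1}+QN^{k/(k+\sigma)}$, so (13) becomes

$$
P_k(\alpha)\ll1+N^\varepsilon\Bigl(\frac{Q^{k+1}}N+QN^{-\sigma/(k+\sigma)}\Bigr).
$$

Lemma 4 gives the stated bounds for $\Delta_k$. For $k=2$ we have $\sigma/(k+\sigma)=1/5$, and Theorem 1 is proved. Theorem 2 follows from the case $k\ge3$ of Proposition 8, which we prove next. ∎

## 6. Proof of Proposition 8 for higher powers

We use the following published estimate. If $k\ge3$, $v\ge1$, $(u,v)=1$ and $|\theta-u/v|\le v^{-2}$, then

$$
S(\theta)\ll L^{1+\varepsilon}\Bigl(\frac1v+\frac1L+\frac v{L^k}\Bigr)^{\sigma}.\tag{14}
$$

With exponent $2^{1-k}$ this is Weyl's inequality [16, Lemma 2.4]. With exponent $1/(k(k-1))$ it is [10, Theorem 5], a consequence of the sharp Vinogradov mean value theorem [11].

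Define

$$
\lambda(\theta)=\min_{v\in\mathbb N}\max\bigl(v,\ L^k\|v\theta\|\bigr),\qquad\mu(\theta)=\min(\lambda(\theta),L).
$$

Both are at least $1$. We first show that

$$
S(\theta)\ll L^{1+\varepsilon}\mu(\theta)^{-\sigma}.\tag{15}
$$

Write $\mu=\mu(\theta)$. Dirichlet's theorem gives coprime $u,v$ with $1\le v\le2L^k/\mu$ and $|v\theta-u|\le\mu/(2L^k)$. In particular $|\theta-u/v|\le v^{-2}$. Since $L^k\|v\theta\|\le\mu/2<\lambda(\theta)$, the definition of $\lambda$ forces $v\ge\lambda(\theta)\ge\mu$. Each term in the bracket in (14) is therefore at most $2/\mu$, which proves (15).

Let $1\le T\le L$. If $1\le h\le H$ and $\lambda(h\alpha)\le T$, then $h$ divides a positive integer $n=hv\le HT$ with $\|\alpha n\|\le T/L^k$. By (8) and (10), the number of such $n$ is

$$
\ll\frac{HT^2}{L^k}+\frac{HT}r+\frac{rT}{L^k}\ll\frac{HT}L .
$$

The divisor bound now gives

$$
\#\{1\le h\le H:\ \lambda(h\alpha)\le T\}\ll(HL)^\varepsilon\,\frac{HT}L .
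$$

Split the $h$ with $\lambda(h\alpha)\le L$ into the ranges $T/2<\lambda(h\alpha)\le T$, where $T=2^{-j}L\ge1$ and $j\ge0$. The remaining $h$ have $\mu(h\alpha)=L$. Thus

$$
\sum_{h=1}^H\mu(h\alpha)^{-\sigma}\ll HL^{-\sigma}+(HL)^\varepsilon\frac HL\sum_TT^{1-\sigma}\ll(HL)^\varepsilon HL^{-\sigma}.
$$

Together with (11) and (15), this yields

$$
W(\beta)\le\frac LH+\frac2H\sum_{h=1}^H|S(h\alpha)|\ll\frac LH+(HL)^\varepsilon L^{1-\sigma}.\qquad∎
$$

## 7. Proof of Corollary 3

Expressing primitive characters through Gauss sums, as in the proof of [14, Theorem 7.13], gives

$$
\sum_{q\le Q}\ \sum_{\chi\bmod q^2}^{*}\Bigl|\sum_{n\le N}c_n\chi(n)\Bigr|^2\le\Delta_2(Q,N)\sum_{n\le N}|c_n|^2.\tag{16}
$$

The term $q=1$ contributes $O(1)$ to the sixth moment. Let $1<q\le Q$, and let $\chi$ be primitive modulo $q^2$ with $\chi(-1)=(-1)^j$, where $j\in\{0,1\}$. The approximate functional equation [14, Theorem 5.3] gives

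$$
|L(\tfrac12,\chi)|\le2\Bigl|\sum_{n\ge1}\frac{\chi(n)}{\sqrt n}V_j\Bigl(\frac nq\Bigr)\Bigr|,\qquad
V_j(x)=\frac1{2\pi i}\int_{(\varepsilon)}\frac{\Gamma(\frac14+\frac j2+\frac s2)}{\Gamma(\frac14+\frac j2)}(\sqrt\pi\,x)^{-s}\frac{ds}s .
$$

The function $V_j$ decays faster than any power, so the terms with $n>Q^{1+\varepsilon}$ contribute $O(1)$. In the other terms we insert the integral and apply Stirling's formula and Hölder's inequality. This gives

$$
|L(\tfrac12,\chi)|^6\ll1+Q^{6\varepsilon}\int_{\mathbb R}|D(t,\chi)^3|^2e^{-|t|/2}\,dt,\qquad D(t,\chi)=\sum_{n\le Q^{1+\varepsilon}}\frac{\chi(n)}{n^{1/2+\varepsilon+it}}.
$$

We have $D(t,\chi)^3=\sum_{n\le N}c_n(t)\chi(n)$ with $N=\lceil Q^{3+3\varepsilon}\rceil$. The coefficients do not depend on $q$ or $\chi$, and $|c_n(t)|\le\tau_3(n)n^{-1/2}$. Hence $\sum_n|c_n(t)|^2\ll Q^\varepsilon$. By (16) and Theorem 1, the sixth moment is $O(Q^{17/5+O(\varepsilon)})$. ∎
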